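\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\D}{\mathsf D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bnu}{\boldsymbol\nu}

\begin{document}

\title[Asymptotic Fr\"oberg conjecture and $h$-function]{Asymptotic Fr\"oberg conjecture, $h$-function and Hilbert-Kunz multiplicity}
\author{Claude}
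\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $r$ general forms in $n$ variables over an infinite field, with degrees growing linearly in a parameter $N$. For all $n$, all $r$ and all ratios of the degrees, we prove that their Hilbert function is exactly the one conjectured by Fr\"oberg, outside a window of $o(N)$ degrees around the socle degree. From this we obtain the optimal lower bound for the $h$-function $h_{I,J}$ of Meng and Mukhopadhyay, in terms of the multiplicity of $I$ and the $I$-adic orders of the generators of $J$. In particular, we determine the infimum of $e_{HK}(R)/e(R)$ over the local rings of any given dimension, embedding dimension and characteristic. The main tool is a tower of $t$-structures on complexes of graded modules, which computes the asymptotic cohomology of such a complex after general forms are substituted for the variables.
\end{abstract}

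\maketitle
\tableofcontents

\section{Introduction}

For a noetherian local ring $(R,\mathfrak m)$ of characteristic $p>0$ and dimension $n\geq 2$, the Hilbert-Kunz multiplicity is at least $1/n!$ times the Hilbert-Samuel multiplicity. Watanabe and Yoshida asked whether this inequality is always strict \cite{WY}. Hanes showed that it is, with a margin depending on the number of generators of the ideal \cite{Ha}. Meng and Mukhopadhyay \cite{MM} gave another proof of the strictness through the \emph{$h$-function}
\[h_{I,J}(s)=\lim_{q=p^e\to\infty}\frac{1}{q^n}\,l\Big(\frac{R}{I^{\lceil sq\rceil}+J^{[q]}}\Big),\]
which for $\mathfrak m$-primary ideals interpolates between $e(I)s^n/n!$ and $e_{HK}(J)$.

How small can an $h$-function be? One expects the smallest values when the generators of $J$ are as general as possible. So the question leads to the Hilbert function of an ideal of general forms. Fr\"oberg conjectured a formula for this function in 1985; see Conjecture \ref{co:Froberg}. The conjecture is open for $n\geq4$. It also governs the generic degree bounds for tight closure in \cite{BFW}. In this article we prove an asymptotic form of Fr\"oberg's conjecture, and use it to answer the question above.

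Fix $r\geq n\geq2$ and $a=(a_1,\dots,a_r)\in\mathbb R_{>0}^r$. For $\sigma\subseteq\{1,\dots,r\}$, put $a_\sigma=\sum_{i\in\sigma}a_i$. With $x_+=\max\{x,0\}$, set
\[\varphi_a(t)=\frac1{(n-1)!}\sum_\sigma(-1)^{|\sigma|}(t-a_\sigma)_+^{n-1}.\]
This function is positive for small $t>0$ and vanishes for $t\geq\sum a_i$. Let $\tau=\tau(a)$ be its first positive zero. We prove:\\

\noindent\textbf{Theorem A:} (Theorem \ref{th:Froberg}) Let $S$ be a polynomial ring in $n$ variables over an infinite field. Let $d_i=d_i(N)$ be integers with $d_i/N\to a_i$, and let $\epsilon>0$. For all large $N$, general forms $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$ have the following properties.
\begin{enumerate}
\item The Koszul homology $H_i(f;S)_j$ vanishes for all $i\geq1$ and $j\leq(\tau-\epsilon)N$.
\item The ideal $(f_1,\dots,f_r)$ contains all forms of degree $j\geq(\tau+\epsilon)N$.
\item Fr\"oberg's conjecture holds in every degree $j$ with $|j-\tau N|\geq\epsilon N$.
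\end{enumerate}
\medskip

Thus the socle degree of $S/(f)$ is $\tau N+o(N)$, and there are no syzygies other than the Koszul ones until that degree is nearly reached. We do not settle the conjecture inside the remaining window; see Question \ref{qe:window}.\\

\noindent\textbf{Earlier work on Fr\"oberg's conjecture:} The conjecture is known for $r\leq n$, for $n=2$ \cite{Fr}, for $n=3$ \cite{An}, and for $r=n+1$ in characteristic zero \cite{St}. For forms of equal degree $d$, it is known in degree $d+1$ \cite{HL}, in degree $d+2$ when $d>2$ \cite{BDL}, and in many cases where $r$ is large compared to $d$ \cite{Ne}. The result closest to Theorem A is due to Wang \cite{Wa}. Using explicit products of linear forms, it treats six forms of equal degree in four variables, outside a narrow window of degrees.

Theorem A places no restriction on $n$, $r$, $a$ or the characteristic. In particular, it covers the range $n+2\leq r<2^{n-1}$ for equal degrees. There the Koszul relations, and in general the higher relations among them, enter the predicted formula.\\

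\noindent\textbf{The optimal lower bound for $h$-functions:} For $s\geq0$, set
\[\Phi_a(s)=\int_0^{\min\{s,\tau\}}\varphi_a(t)\,dt.\]
For $a=(1,\dots,1)$, denote the final value of $\Phi_a$ by
\[\kappa(n,r)=\frac1{n!}\sum_{i}(-1)^i\binom ri(\tau-i)_+^n.\]

\noindent\textbf{Theorem B:} (Theorems \ref{th:lower}, \ref{th:sharp}) Fix a prime $p$ and positive integers $a_1,\dots,a_r$.
\begin{enumerate}
\item Let $(R,\mathfrak m)$ be a local ring of characteristic $p$ and dimension $n$. Let $I$ be $\mathfrak m$-primary, and let $J=(g_1,\dots,g_r)$ with $g_i\in I^{a_i}$. Then $h_{I,J}(s)\geq e(I)\Phi_a(s)$ for all $s\geq0$.
\item There is a sequence of such triples $(R,I,J)$ for which $h_{I,J}/e(I)$ converges uniformly to $\Phi_a$.
\item The infimum of $e_{HK}(R)/e(R)$, over local rings of characteristic $p$, dimension $n$ and embedding dimension $r$, equals $\kappa(n,r)$.
\end{enumerate}
\medskip

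The number $\kappa(n,n+1)$ is the constant found by Buchweitz and Chen for homogeneous hypersurfaces \cite{BC}. For $r\geq2^{n-1}$ one has $\tau\leq2$, and $\kappa(n,r)$ reduces to Hanes' constant $r/\big(n!\,(r^{1/(n-1)}-1)^{n-1}\big)$. Note that the inequality (1) itself needs the results behind Theorem A. Fr\"oberg's lower bound for Hilbert series \cite{Fr} is only lexicographic, so it gives no bound on lengths.\\

\noindent\textbf{A tower of $t$-structures:} We treat all complexes at once, rather than the Koszul complex alone. Let $T=k[y_1,\dots,y_r]$, where $y_i$ has positive integer degree $a_i$, and fix $t\in\mathbb Q\setminus\ZZ$. Let $Y$ be a bounded complex of finitely generated graded free $T$-modules. For $\bnu=(\nu_1,\dots,\nu_m)\in\ZZ_{>0}^m$ with $t\bnu\in\ZZ^m$, form a complex on $(\PP^1)^m$ as follows: replace $T(-c)$ by $\cO((t-c)\bnu-\mathbf 1)$, and replace $y_i$ by a general section $f_i$ of $\cO(a_i\bnu)$. Denote its hypercohomology by $H^i_{\bnu}(Y)$. Let $\chi_m$ be the additive function on complexes with $\chi_m(T(-c))=(t-c)^m$.\\

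\noindent\textbf{Theorem C:} (Theorems \ref{th:tower}, \ref{th:cohomology}) For every $m$, the bounded derived category of finitely generated graded $T$-modules has a bounded $t$-structure with noetherian heart, whose cohomology functors $\cH^i_m$ satisfy
\[\lim_{\nu_1\to\infty}\cdots\lim_{\nu_m\to\infty}\frac{\dim H^i_{\bnu}(Y)}{\nu_1\cdots\nu_m}=\chi_m(\cH_m^i(Y))\qquad\text{for all $Y$ and $i$}.\]
\medskip

So any asymptotic failure of maximal rank is explained by a map of complexes over $T$. In Section \ref{se:Koszul} we use the $\ZZ^r$-grading to rule out such a map for the Koszul complex. In Section \ref{se:forms} a toric degeneration carries the result to projective space, and a zero estimate turns asymptotic vanishing into exact vanishing.

The method combines several known ideas. Iterated tilting, with a Bogomolov-Gieseker inequality at each stage, comes from Bayer, Macr\`\i\ and Toda \cite{BMT}. Families of objects of a heart over a curve were studied by Abramovich and Polishchuk \cite{AP}, and used inductively by Liu \cite{Liu}. The property \eqref{eq:twist} below is a form of the Bayer property in Li's construction of stability conditions \cite{Li}. Theorem \ref{th:GM} is an analogue of the Grauert-M\"ulich theorem \cite{GM}, and the zero estimate is modelled on the proof of Faltings' product theorem \cite{Fa}. We prove the versions that we need.\\

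\noindent\textbf{Notation and conventions:} Local rings are noetherian and $F$-finite, and $l(-)$ denotes length. The field $k$ is algebraically closed and uncountable, of any characteristic. This is no loss in Theorem A, since the generic rank of a matrix does not change under field extension. All modules over graded rings are graded, and morphisms have degree zero. We write $Y(c)$ for the twist of the grading and $Y[i]$ for the cohomological shift.

\section{Background material}

We recall the results used later, and fix notation for graded complexes. The limit defining $h_{I,J}$ exists whenever $I+J$ is $\mathfrak m$-primary. It is non-decreasing in $s$, and equals $e_{HK}(J)$ for large $s$ when $J$ is $\mathfrak m$-primary; see \cite[Section 3]{MM}.

\begin{conjecture}[Fr\"oberg \cite{Fr}]\label{co:Froberg}
Let $f_1,\dots,f_r\in S=k[x_1,\dots,x_n]$ be general forms of degrees $d_1,\dots,d_r$. Write $\prod_i(1-z^{d_i})/(1-z)^n=\sum_j c_jz^j$. Then $\dim(S/(f))_j=c_j$ if $c_0,\dots,c_j$ are all positive, and $(S/(f))_j=0$ otherwise.
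\end{conjecture}

The next inequality is the one on which the convexity technique of \cite{MM} rests.

\begin{theorem}[see {\cite[Theorem 1.1]{BS}}]\label{th:BS}
If $A$ is a graded quotient ring of $S$, then $\dim A_j/\dim S_j$ is non-increasing in $j\geq0$.
\end{theorem}

A \emph{torsion pair} in an abelian category is a pair $(\mathcal T,\mathcal F)$ of full subcategories such that $\Hom(\mathcal T,\mathcal F)=0$, and every object has a subobject in $\mathcal T$ with quotient in $\mathcal F$.

\begin{theorem}[see {\cite[Chapter I]{HRS}}]\label{th:HRS}
Let $(\mathcal T,\mathcal F)$ be a torsion pair in the heart of a bounded $t$-structure. The objects $Y$ with $\cH^{-1}(Y)\in\mathcal F$, $\cH^0(Y)\in\mathcal T$ and no other cohomology form the heart of a bounded $t$-structure, called the tilt.
\end{theorem}

A \emph{weighted ring} is a polynomial ring $T$ over $k$ in finitely many variables of positive integer degrees. Let $\D(T)$ be the bounded derived category of finitely generated graded $T$-modules. Its $\Hom$ spaces are finite dimensional. Each object is represented by a minimal free complex, whose basis elements we call the \emph{generators} of the object.

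An \emph{extension} is a graded map $T\to T'$ which identifies $T'$ with a weighted ring $T[u_1,\dots,u_s]$, where $s\geq0$. In particular, graded automorphisms are extensions. We denote base change by $Y\mapsto Y_{T'}$. It is faithful, since
\begin{equation}\label{eq:hom}
\Hom(Y_{T[u]},Z_{T[u]})=\bigoplus_{l\geq0}\Hom(Y(l\deg u),Z).
\end{equation}

Until the end of Section \ref{se:Koszul}, we fix $t\in\mathbb Q\setminus\ZZ$. Each function $\chi_c$ takes values in a discrete subgroup of $\mathbb Q$, and is unchanged by extensions. Let $\cM^c\subseteq\D(T)$ consist of the modules of codimension at least $c$. If a module has class $\sum_b n_b[T(-b)]$, then $\sum_bn_be^{(t-b)x}$ is positive for small $x>0$ when the module is nonzero, and its order at $x=0$ is the codimension. Hence, for $Z\in\cM^c$,
\begin{equation}\label{eq:modules}
\chi_b(Z)=0\ \text{ for }b<c,\qquad\chi_c(Z)\geq0,\qquad\chi_c(Z)=0\iff Z\in\cM^{c+1}.
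\end{equation}

\section{A tower of $t$-structures}

In this section we construct the $t$-structures of Theorem C, for all weighted rings simultaneously. The induction on $m$ is organized by the following condition.\\

\noindent\textbf{Condition $\mathbf T_m$:} For each weighted ring $T$ we are given a bounded $t$-structure on $\D(T)$, with heart $\cA(T)$, such that:
\begin{enumerate}
\item base change along every extension is $t$-exact;
\item $\cA(T)$ is noetherian;
\item every $Y\in\cA(T)$ satisfies $(\chi_m(Y),\chi_{m+1}(Y))\geq(0,0)$ in the lexicographic order, and the objects of $\cA(T)$ for which equality holds are exactly the objects of $\cM^{m+2}$.
\end{enumerate}
\medskip

By \eqref{eq:modules}, the standard $t$-structures satisfy Condition $\mathbf T_0$.

\begin{theorem}\label{th:tower}
For every $m\geq0$, there is a family of $t$-structures satisfying Condition $\mathbf T_m$.
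\end{theorem}

For the rest of the section, assume that Condition $\mathbf T_m$ holds. Subobjects and quotients are taken in $\cA=\cA(T)$. We call $\chi_m(Y)$ the \emph{rank} of $Y\in\cA$. An object is \emph{null} if its rank is zero, and \emph{small} if it lies in $\cM^{m+2}$. Both classes are closed under subobjects, quotients and extensions of objects. A short exact sequence of small objects is an exact sequence of modules. So $\cM^c$ has the same closure properties for every $c\geq m+2$.

An object is \emph{torsion free} if it has no nonzero null subobject. The \emph{slope} is $\mu=\chi_{m+1}/\chi_m$, with $\mu=\infty$ on null objects. A nonzero torsion free object is \emph{semistable} if no nonzero subobject has larger slope. The \emph{saturation} of $W\subseteq F$ is the preimage of the largest null subobject of $F/W$. Saturating preserves the rank and does not decrease $\chi_{m+1}$.

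Applying \eqref{eq:hom} to a new variable of degree $c$, we get
\begin{equation}\label{eq:twist}
\D^{\leq0}(c)\subseteq\D^{\leq0}\quad\text{and}\quad\D^{\geq0}(-c)\subseteq\D^{\geq0}\qquad\text{for }c\geq0.
\end{equation}

\subsection{Descent of subobjects}

Let $T'=T[u_1,\dots,u_s]$ and $F\in\cA(T)$. Let $W\subseteq F_{T'}$ be a subobject, with quotient $G$. For $u\in\{u_1,\dots,u_s\}$, adjoin a variable $g$ of the same degree as $u$. Let $\theta_u:T'\to T'[g]$ send $u$ to $u+g$ and fix the other variables. Since $\theta_u$ fixes $T$, we have a map
\[\psi_u:\theta_u^*W\longrightarrow F_{T'[g]}\longrightarrow G_{T'[g]}.\]

\begin{lemma}\label{le:descent}
\begin{enumerate}
\item If $\psi_u\neq0$, then $\psi_u=g^l\psi'$ for some $l\geq0$ and some $\psi'$ whose restriction $\bar\psi\in\Hom(W(l\deg u),G)$ to $g=0$ is nonzero.
\item If $\psi_u=0$ for all $u$, then $W$ is the base change of a subobject of $F$.
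\end{enumerate}
\end{lemma}

\begin{proof}
(1) The triangle $G_{T'[g]}(-\deg u)\xrightarrow{g}G_{T'[g]}\to G$ shows that a map which vanishes at $g=0$ is divisible by $g$. Repeated division stops, because $\Hom(\theta_u^*W(c),G_{T'[g]})=0$ for $c\gg0$.

(2) We have $\theta_u^*W\subseteq W_{T'[g]}$. The involution $(u,g)\mapsto(u+g,-g)$ interchanges these two subobjects, so they are equal. Thus over $T'[g_1,\dots,g_s]$ the subobject $W$ is fixed by each substitution $u_i\mapsto u_i+g_i$, and hence by their composite. Take the derived base change of the resulting isomorphism along $g_i\mapsto-u_i$. It identifies $W\to F_{T'}$ with the base change to $T'$ of the map $V\to F$ obtained by setting all $u_i=0$. Base change to $T'$ is faithful and $t$-exact, so $V$ is a subobject of $F$.
\end{proof}

\subsection{Restriction to generic rational curves}

Fix $\nu\geq1$. For each variable $y$ of $T$, of degree $a$, introduce variables $y_0,\dots,y_{\nu a}$ of degree $a$, and put
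\[y(z)=\sum_{i=0}^{\nu a}y_iz_0^{\nu a-i}z_1^i.\]
Let $T^{[\nu]}$ be the weighted ring on all the new variables. Given a free complex $Y$ over $T$, replace $y$ by $y(z)$ and $T(-c)$ by $T^{[\nu]}(-c)\otimes\cO_{\PP^1}(-\nu c)$. This gives a complex $Y^{[\nu]}$ on $\PP^1$. Define
\[\Psi_jY=R\Gamma(\PP^1,Y^{[\nu]}\otimes\cO(j))\in\D(T^{[\nu]}).\]
These functors commute with adjoining variables to $T$. Since $\chi(\cO(j-\nu c))=j+1-\nu c$,
\begin{equation}\label{eq:RR}
\chi_b(\Psi_jY)=\nu\chi_{b+1}(Y)+(j+1-\nu t)\chi_b(Y)\qquad\text{for all }b\geq0.
\end{equation}

For $0\neq z\in k^2$, the map $y\mapsto y(z)$ is an extension, and the fiber $Y_z$ of $Y^{[\nu]}$ is the corresponding base change of $Y$. We regard $T$ as a subring of $T^{[\nu]}$ by means of the point $o=(1,0)$. A nonzero linear form $\ell$ vanishing at $z$ gives a triangle
\begin{equation}\label{eq:triangle}
\Psi_{j-1}Y\xrightarrow{\ \ell\ }\Psi_jY\longrightarrow Y_z.
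\end{equation}
For $Y\in\cA$, set $M_jY=\cH^0(\Psi_jY)$ and $M'_jY=\cH^1(\Psi_jY)$.

We use the following remark several times: \emph{if every nonzero $\ell$ induces an isomorphism $\cH^i(\Psi_{j-1}Y)\to\cH^i(\Psi_jY)$, then both objects are zero.} Otherwise $z_0^{-1}z_1$ would be an element without eigenvalues in a nonzero finite dimensional $k$-algebra.

\begin{lemma}\label{le:curves}
Let $Y\in\cA$. Then $\cH^i(\Psi_jY)=0$ for $i\neq0,1$, and $M_j'Y=0$ for $j\gg0$. For every $z$, there is an exact sequence
\begin{equation}\label{eq:five}
0\to M_{j-1}Y\to M_jY\to Y_z\to M'_{j-1}Y\to M'_jY\to0.
\end{equation}
In particular, $M_j'Y$ has a finite filtration whose factors are quotients of $Y_o$.
\end{lemma}

\begin{proof}
Each $Y_z$ lies in the heart. So the first assertion and \eqref{eq:five} follow from \eqref{eq:triangle} and the remark. Since the heart is noetherian, the surjections $z_1:M'_{j-1}Y\to M_j'Y$ are isomorphisms for $j\gg0$. Then every $\ell$ is an isomorphism, because a surjective endomorphism of a noetherian object is invertible. Apply the remark again.
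\end{proof}

\begin{proposition}\label{pr:HN}
Torsion freeness and semistability are preserved by extensions. Every torsion free object has a Harder-Narasimhan filtration, that is, a finite filtration with semistable factors of strictly decreasing slopes.
\end{proposition}

\begin{proof}
Call an object \emph{pure} if it has no nonzero small subobject. Let $F$ be pure, and let $W$ be the largest small subobject of $F_{T'}$. Every twist $W(c)$ is small, so $\Hom(W(c),F_{T'}/W)=0$. By Lemma \ref{le:descent}, $W$ descends to $T$, and hence $W=0$. Thus purity is preserved by extensions.

Now let $F\neq0$ be pure, and let $W\subseteq F_{T'}$ be any subobject. Taking $\nu=1$ in \eqref{eq:RR},
\[\chi_{m+1}(W)+(1-t)\chi_m(W)=\chi_m(\Psi_0W)\leq\chi_m(M_0W)\leq\chi_m(M_0F).\]
Also $0\leq\chi_m(W)\leq\chi_m(F)$. So $\chi_{m+1}(W)$ is bounded above, independently of $T'$. By discreteness, we may choose $T'$ and $W\neq0$ maximizing $(\mu,\chi_m,\chi_{m+1})$ lexicographically. Enlarging $W$ by a small object, we may assume that $F_{T'}/W$ is pure.

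After any further extension, $W$ contains every subobject $W'$ of $F$ with the same slope. Indeed, $W+W'$ also has that slope. So $(W+W')/W$ is small by maximality, and zero by purity. Taking $W'=\theta_u^*W$ and using Lemma \ref{le:descent}, we see that $W$ descends to $T$.

Thus we have found $W\subseteq F$ which is null, or else semistable after every extension. The quotient $F/W$ is pure, and after every extension its nonzero subobjects have slope less than $\mu(W)$. If $F$ is torsion free, then $\mu(W)<\infty$, so $F$ stays torsion free. If $F$ is semistable, then $W=F$. Induction on the rank gives the filtration.
\end{proof}

Let $G$ be torsion free and $c\geq0$. By Proposition \ref{pr:HN} and \eqref{eq:hom},
\begin{equation}\label{eq:null}
\Hom(Z(c),G)=0\qquad\text{for every null object }Z.
\end{equation}
Combining this with \eqref{eq:twist}, we see that if $M\to W$ is a map in $\cA$ with null cokernel, then
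\begin{equation}\label{eq:inj}
\Hom(W(c),G)\longrightarrow\Hom(M(c),G)\quad\text{is injective}.
\end{equation}

Let $F\neq0$ be torsion free. The rank of $M_jF$ is non-decreasing in $j$, so it is constant for $j\ll0$. For such $j$, the image of $M_jF$ in each $F_z$ is null, hence zero. So $M_jF=0$ for $j\ll0$, by the remark. Let
\[W_j=M_jF/z_1M_{j-1}F\subseteq F_o.\]
Multiplication by $z_0$ shows that $W_j\subseteq W_{j+1}$. We have $W_j=0$ for $j\ll0$ and $W_j=F_o$ for $j\gg0$.

Fix a positive integer $\beta$ such that $\beta\chi_m$ is integer valued, and put $\rho=\beta\chi_m(F)$. The \emph{$\nu$-jumps} of $F$ are the integers $e_1\leq\dots\leq e_\rho$ defined by $\beta\chi_m(W_j)=\#\{l: e_l\leq j\}$. They play the role of the splitting type of a vector bundle on $\PP^1$. From \eqref{eq:five} and \eqref{eq:RR},
\begin{equation}\label{eq:jumps}
\begin{gathered}
\beta\chi_m(M_jF)=\sum_l(j+1-e_l)_+,\qquad\beta\chi_m(M_j'F)=\sum_l(e_l-j-1)_+,\\
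\frac1\rho\sum_le_l=\nu(t-\mu(F)).
\end{gathered}
\end{equation}
For $j<e_1$ the object $W_j$ is null, hence zero. Therefore $M_jF=0$ whenever $M_jF$ is null.

\subsection{Tilting}

The next statement is the Bogomolov-Gieseker inequality which allows the induction to continue.

\begin{proposition}\label{pr:BG}
If $F$ is semistable of slope zero, then $\chi_{m+2}(F)<0$.
\end{proposition}

\begin{proof}
We use induction on the rank, over all weighted rings. Take $\nu=1$. By \eqref{eq:RR}, for $j\gg0$,
\[\chi_{m+2}(F)=\chi_{m+1}(M_jF)=\sum_{i\leq j}\chi_{m+1}(W_i).\]
Each term is at most zero, since $F_o$ is semistable. The jumps are integers whose average is $t\notin\ZZ$. So some $W_i$ has rank strictly between $0$ and $\chi_m(F)$. If $\chi_{m+1}(W_i)<0$, we are done. Otherwise, let $W$ be the saturation of $W_i$. Then $W$ and $F_o/W$ are semistable of slope zero and of smaller rank, and we conclude by additivity.
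\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tower}]
Let $\mathcal F$ consist of the torsion free objects whose Harder-Narasimhan slopes are at most zero. Let $\mathcal T$ consist of the objects whose largest torsion free quotient has only positive Harder-Narasimhan slopes. By Proposition \ref{pr:HN}, this is a torsion pair which is compatible with extensions. Let $\cA'$ be its tilt; see Theorem \ref{th:HRS}. We verify Condition $\mathbf T_{m+1}$ for $\cA'$. Part (1) is clear.

For (3), let $Y\in\cA'$. Then $\chi_{m+1}(Y)=\chi_{m+1}(\cH^0Y)-\chi_{m+1}(\cH^{-1}Y)\geq0$. Equality holds exactly when $\cH^0Y$ is small and $\cH^{-1}Y$ is zero or semistable of slope zero. In that case Proposition \ref{pr:BG} and \eqref{eq:modules} give $\chi_{m+2}(Y)\geq0$, with equality exactly when $Y\in\cM^{m+3}$. Also $\cM^{m+3}\subseteq\mathcal T\subseteq\cA'$.

For (2), let $Y_0\to Y_1\to\cdots$ be surjections in $\cA'$, with kernels $K_i\subseteq Y_i$. After discarding finitely many terms, $\chi_{m+1}(K_i)=0$ and $\cH^0Y_i\cong\cH^0Y_{i+1}$ for all $i$. With $F_i=\cH^{-1}Y_i$, we get exact sequences
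\[0\to\cH^{-1}K_i\to F_i\to F_{i+1}\to\cH^0K_i\to0\]
in $\cA$, where $\cH^0K_i$ is small. The ranks of the $F_i$ are non-increasing, so we may assume that they are constant. Then $\cH^{-1}K_i=0$. Thus $F_0\subseteq F_1\subseteq\cdots$ are torsion free objects with small quotients $Z_i=F_i/F_0$. We must show that this chain stabilizes.

Suppose it does not. Let $c\geq m+2$ be the least codimension which occurs infinitely often among the nonzero modules $F_{i+1}/F_i$. After discarding more terms, all $Z_i$ lie in $\cM^c$ and $\chi_c(Z_i)\to\infty$. Take $\nu=1$, and fix $j$ with $M_jF_0=0$. By Lemma \ref{le:curves}, $M_j'Z_i\in\cM^c$. So \eqref{eq:RR} and \eqref{eq:modules} give
\[\chi_m(M_jZ_i)=0,\qquad\chi_{c-1}(M_jZ_i)=\chi_c(Z_i).\]
By the first equality, $M_jF_i\subseteq M_jZ_i$ is null, and hence zero. So the $M_jZ_i$ form an increasing chain of subobjects of $M_j'F_0$. That chain stabilizes, which contradicts the second equality.
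\end{proof}

From now on, $\cA_m$ and $\cH^i_m$ denote the hearts and cohomology functors obtained from the standard $t$-structures by $m$ such tilts.

\section{Asymptotic cohomology on products of lines}

We show that the jumps of a semistable object are nearly equal when $\nu$ is large, and deduce Theorem C. Until Theorem \ref{th:cohomology} we work in $\cA=\cA_m$.

\begin{lemma}\label{le:twistbound}
Let $W,G$ be nonzero and torsion free. Let $e^+$ be the largest $1$-jump of $W$, and $e^-$ the smallest $1$-jump of $G$. Then $\Hom(W(c),G)=0$ for all $c\geq0$ with $c>e^+-e^-$.
\end{lemma}

\begin{proof}
Take $\nu=1$, $j=e^--1$ and $M=M_{j+c}W$. Then $\Psi_jG\in\D^{\geq1}$, and $M\to W_o$ has null cokernel. Note that $\Psi_j(W(c))=(\Psi_{j+c}W)(c)$. So for any map $W(c)\to G$, the composite $M(c)\to W_o(c)\to G_o$ factors through $\Psi_jG$. This composite is zero by \eqref{eq:twist}. Hence the given map is zero by \eqref{eq:inj}.
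\end{proof}

\begin{theorem}\label{th:GM}
Let $F$ be semistable. As $\nu\to\infty$, every $\nu$-jump of $F$ equals $\nu(t-\mu(F))+O(\sqrt\nu)$.
\end{theorem}

\begin{proof}
The number of jumps is independent of $\nu$, and their average is given by \eqref{eq:jumps}. So it suffices to bound the gaps between consecutive jumps. Suppose that $W_j,\dots,W_{j+\gamma}$ have the same rank, strictly between $0$ and $\chi_m(F)$. We derive a contradiction when $\gamma\geq C\sqrt\nu$, for a constant $C$ depending only on $F$. Let $T'=T^{[\nu]}$, let $W$ be the common saturation of $W_j,\dots,W_{j+\gamma}$ in $F_o=F_{T'}$, and put $G=F_o/W$.

\medskip
\noindent\textbf{Step 1:} \emph{$\Hom(W(c),G)=0$ for $c>\gamma$.} Put $\delta=\chi_{m+1}-\mu(F)\chi_m$. By \eqref{eq:RR},
\[\sum_i\delta(W_i)=\nu\big(\chi_{m+2}(F)-\mu(F)\chi_{m+1}(F)\big).\]
All terms on the left are at most zero, and $\delta(W_i)\leq\delta(W)\leq0$ for $j\leq i\leq j+\gamma$. Hence $\delta(W)=O(\nu/\gamma)$. So $\mu(W)$ and $\mu(G)$ both equal $\mu(F)+O(\nu/\gamma)$.

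Now consider $1$-jumps over the ring $T'$. The functors $M_i$ preserve injections, and the functors $M_i'$ preserve surjections. So the $1$-jumps of $W$ are bounded below, and those of $G$ are bounded above, by constants depending only on $F$. Their averages are $t-\mu(W)$ and $t-\mu(G)$. In the notation of Lemma \ref{le:twistbound}, it follows that $e^+-e^-\leq C'(1+\nu/\gamma)$, where $C'$ depends only on $F$. This is at most $\gamma$ if $C$ is large, and the lemma applies.

\medskip
\noindent\textbf{Step 2:} \emph{$W$ descends to $T$.} Suppose not. By Lemma \ref{le:descent}, there is a variable $u=y_i$ with $i\geq1$, of degree $a$ say, such that $\psi_u=g^l\psi'$ and $0\neq\bar\psi\in\Hom(W(la),G)$. By Step 1, $l\leq\gamma$.

Let $B=T'[g,g']/(g,g')^{l+1}$, where $g,g'$ have degree $a$. Let $\theta:T'\to B$ be the substitution $y_i\mapsto y_i+g$, $y_{i-1}\mapsto y_{i-1}-g'$. For a complex $Z$ over $T'$, put
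\[\cJ Z=(Z\otimes_{T',\theta}B)(la),\]
regarded as a complex over $T'$ through the ordinary inclusion $T'\subseteq B$. The $(g,g')$-adic filtration gives a natural map $\cJ Z\to Z(la)$, whose fiber is filtered by copies of $Z(ca)$ with $0\leq c<l$. By \eqref{eq:twist}, both this fiber and $\cJ Z$ lie in $\D^{\leq0}$ if $Z$ does.

Define a $T'\otimes\cO_{\PP^1}$-linear map $\pi:B(la)\otimes\cO_{\PP^1}\to T'\otimes\cO_{\PP^1}(l)$ by taking the part of degree $l$ in $g,g'$ and substituting $(g,g')=(z_0,z_1)$. It kills all multiples of $gz_1-g'z_0$. On the other hand,
\[\theta(y(z))-y(z)=z_0^{\nu a-i}z_1^{i-1}(gz_1-g'z_0).\]
So $\pi$ commutes with the differentials of $F^{[\nu]}$, and induces a map $\cJ\Psi_jF\to\Psi_{j+l}F$. On the fiber at $o$, it induces the map $\pi_o:\cJ F_o\to F_o$ which extracts the coefficient of $g^l$.

Put $M=M_jF$, and consider the composite
\[\cJ M\longrightarrow\cJ W\longrightarrow\cJ F_o\xrightarrow{\ \pi_o\ }F_o\longrightarrow G.\]
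It factors through $\Psi_{j+l}F\to F_o\to G$. Since $\cJ M\in\D^{\leq0}$, it even factors through $M_{j+l}F\to G$. So it is zero, because $W_{j+l}\subseteq W$.

The map $\cJ W\to G$ in this composite is obtained by setting $g'=0$, applying $\psi_u$, and extracting the coefficient of $g^l$. As $\psi_u=g^l\psi'$, the composite also equals
\[\cJ M\longrightarrow M(la)\longrightarrow W(la)\xrightarrow{\ \bar\psi\ }G.\]
The first arrow has fiber in $\D^{\leq0}$, so the map $M(la)\to G$ is zero. Then $\bar\psi=0$ by \eqref{eq:inj}, a contradiction.

\medskip
\noindent\textbf{Step 3:} \emph{The descended subobject destabilizes $F$.} Write $W=V_o$ with $V\subseteq F$, and let $i\leq j$. The map $M_iF\to(F/V)_z$ vanishes for $z=o$. The group $\mathrm{GL}_2(k)$ acts on $T^{[\nu]}$ by graded automorphisms, compatibly with its action on $z$. These automorphisms are $t$-exact. So the map vanishes for every $z$.

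Now $\Hom^\bullet(M_iF,(F/V)^{[\nu]}\otimes\cO(i))$ is a bounded complex of vector bundles on $\PP^1$, whose fibers have no cohomology in negative degrees. It is therefore quasi-isomorphic to a complex of vector bundles in nonnegative degrees. So a hypercohomology class of degree zero which vanishes in every fiber is zero. Hence $M_iF\to\Psi_i(F/V)$ is zero, and $M_iV=M_iF$ for all $i\leq j$.

It follows that the $\nu$-jumps of $V$ are exactly those $\nu$-jumps of $F$ which are at most $j$. Their average is smaller than the average of all $\nu$-jumps of $F$. By \eqref{eq:jumps}, $\mu(V)>\mu(F)$, which contradicts semistability.
\end{proof}

Recall the spaces $H^i_{\bnu}(Y)$ from the introduction. The limits below run over integers $\nu_j$ with $t\nu_j\in\ZZ$.

\begin{theorem}\label{th:cohomology}
For all $Y\in\D(T)$ and all $i$,
\[\lim_{\nu_1\to\infty}\cdots\lim_{\nu_m\to\infty}\frac{\dim H^i_{\bnu}(Y)}{\nu_1\cdots\nu_m}=\chi_m(\cH^i_mY).\]
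\end{theorem}

\begin{proof}
Write $\Psi^\nu$ for the functor $\Psi_{\nu t-1}$. The dimension of $H^i_{\bnu}(Y)$ is the generic rank of the $i$-th cohomology module of $\Psi^{\nu_m}\cdots\Psi^{\nu_1}Y$. So it suffices to show, for every $m$ and $Y$, that
\[\lim_{\nu\to\infty}\frac1\nu\chi_m(\cH_m^i\Psi^\nu Y)=\chi_{m+1}(\cH^i_{m+1}Y).\]
Using truncation triangles, we may assume $Y\in\cA_{m+1}$. By \eqref{eq:RR}, $\chi_m(\Psi^\nu Y)=\nu\chi_{m+1}(Y)$. So it is enough to prove that $\cH^i_m\Psi^\nu Y$ has rank $o(\nu)$ for $i\neq0$.

The object $Y$ has a finite filtration with factors of three kinds: null objects of $\cA_m$, semistable objects of positive slope, and objects $F[1]$ with $F$ semistable of slope at most zero. The first kind is covered by Lemma \ref{le:curves}. The other two are covered by Theorem \ref{th:GM} and \eqref{eq:jumps}.
\end{proof}

\section{The Koszul complex}\label{se:Koszul}

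In this section $T=k[y_1,\dots,y_r]$ with $\deg y_i=a_i$, and $t>0$, $m\geq1$. We put $\lambda^i(Z)=\chi_m(\cH_m^iZ)$. Let $K$ be the Koszul complex on the variables, and let $Y\subseteq K$ be the subcomplex spanned by the generators of degree less than $t$. The following dichotomy is the analogue of Fr\"oberg's conjecture for $(\PP^1)^m$.

\begin{theorem}\label{th:Koszul}
Either $\lambda^0(Y)=0$, or $\lambda^i(Y)=0$ for all $i\neq0$.
\end{theorem}

\begin{proof}
Consider the truncation triangle
\[U\longrightarrow Y\xrightarrow{\ w\ }Q,\qquad U\in\D^{\leq-1},\quad Q\in\D^{\geq0},\]
for the $m$-th $t$-structure. Represent $U$ and $Q$ by minimal free complexes. Our aim is to arrange that all their generators have degree in $[0,t)$.

\medskip
\noindent\textbf{Step 1:} \emph{The triangle can be $\ZZ^r$-graded.} Choose multiplicatively independent elements $\xi_1,\dots,\xi_r\in k^*$. The automorphism $y_i\mapsto\xi_iy_i$ of $T$ is $t$-exact, and lifts to a semilinear automorphism $\xi_Y$ of $Y$ acting by $\xi^\alpha$ in multidegree $\alpha$. By functoriality of truncation and minimality of $Q$, there is a semilinear automorphism $\xi_Q$ of the complex $Q$ such that $\xi_Qw\xi_Y^{-1}$ is homotopic to $w$.

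The generalized eigenspaces of $\xi_Q$ refine the grading of $Q$ to a grading by $\ZZ\times k^*$. This group contains $\ZZ^r$ through $\alpha\mapsto(a\cdot\alpha,\xi^\alpha)$. The operator $w'\mapsto\xi_Qw'\xi_Y^{-1}$ acts on the finite dimensional space of chain maps $Y\to Q$, and fixes the homotopy class of $w$. Replacing $w$ by its component in the generalized eigenspace for $1$, we make $w$ homogeneous. The part of $Q$ with degrees outside $\ZZ^r$ is then a direct summand to which $Y$ maps by zero. It vanishes by the universal property of $w$.

\medskip
\noindent\textbf{Step 2:} \emph{All generators of $U$ and $Q$ have multidegree in $\ZZ_{\geq0}^r$.} Fix $i$. Let $b$ be the least $i$-th coordinate of the multidegree of a generator of $U$ or $Q$, and suppose $b<0$. For $Z=U,Y,Q$, let $Z^\flat$ be the quotient of $Z$ by the elements whose $i$-th coordinate exceeds $b$. Then $Y^\flat=0$, so $U^\flat\cong Q^\flat[-1]$.

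The complex $Q^\flat$ is a direct summand of $Q/y_iQ$. The latter is the cone of $Q(-a_i)\to Q$, so it lies in $\D^{\geq-1}$ by \eqref{eq:twist}. Hence $U^\flat\in\D^{\geq0}$, and the projection $U\to U^\flat$ is zero in $\D(T)$. This projection is surjective on cohomology modules. So the minimal complexes $U^\flat$ and $Q^\flat$ of free $T/y_iT$-modules are acyclic, and hence zero. This contradicts the choice of $b$.

\medskip
\noindent\textbf{Step 3:} \emph{Removing the generators of degree greater than $t$.} From now on we retain only the conclusions of Steps 1 and 2, together with
\begin{equation}\label{eq:weak}
\lambda^i(U)=0\ \text{ for }i\geq0,\qquad\lambda^i(Q)=0\ \text{ for }i<0.
\end{equation}
Let $v$ be a generator of $Q$ of largest degree $c$, and suppose $c>t$. Let $\alpha$ be its multidegree, $-b$ its cohomological degree, and $\sigma=\{i:\alpha_i>0\}$. By minimality, taking the coefficient of $v$ is a chain map $\pi:Q\to T(-c)[b]$. We have $\pi w=0$ for degree reasons.

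By Step 2, all coefficients of $dv$ lie in the ideal $(y_i:i\in\sigma)$. So there is a chain map from the dual complex $Q^\vee$ to $(T/(y_i:i\in\sigma))(\alpha)[-b]$, sending $v^*$ to $1$ and the other dual generators to $0$. Dualizing gives a map $\iota:C\to Q$. Here $C$ is the Koszul complex on the $y_i$ with $i\in\sigma$, shifted so that its top generator has the same degrees as $v$. The composite $\pi\iota$ is the projection onto the top generator.

We claim that $|\sigma|>m$. Suppose $|\sigma|\leq m$. Let $D\subseteq(\PP^1)^m$ be the complete intersection of the $f_i$ with $i\in\sigma$, and put $\mathcal L=\cO((c-t)\bnu-\mathbf 1)$. The map $H^{m-b}_{\bnu}(\pi\iota)$ is Serre dual to the restriction $H^0(\mathcal L)\to H^0(\mathcal L|_D)$.

This restriction has rank at least $\eta^m\nu_1\cdots\nu_m$, where $\eta=\min\{1,c-t\}$. To see this, take a grid $\Gamma=\Gamma_1\times\dots\times\Gamma_m\subseteq k^m$ with $|\Gamma_j|=\eta\nu_j$. It imposes independent conditions on $\mathcal L$. Assign a different coordinate $j$ to each $i\in\sigma$, and specialize $f_i$ to the polynomial in that coordinate with simple roots $\Gamma_j$. The zero scheme of these polynomials is smooth of codimension $|\sigma|$ along $\Gamma$. So the points of $\Gamma$ deform with the $f_i$, and a general $D$ contains $|\Gamma|$ points imposing independent conditions.

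Thus $H_{\bnu}^{m-b}(\pi)$ has rank at least $\eta^m\nu_1\cdots\nu_m$. It vanishes on the image of $H^{m-b}_{\bnu}(Y)$. But for every $i$, the cokernel of $H_{\bnu}^i(Y)\to H_{\bnu}^i(Q)$ has dimension at most
\[\min\{\dim H^i_{\bnu}(Q),\ \dim H^{i+1}_{\bnu}(U)\}.\]
This contradicts \eqref{eq:weak} and Theorem \ref{th:cohomology}, and proves the claim.

More than $m$ general sections $f_i$ have no common zero. So $\lambda^i(C)=0$ for all $i$. Replace $Q$ by the cone of $\iota$, and $U$ by the fiber of the new map $Y\to Q$. This preserves \eqref{eq:weak}. In the cone, $v$ cancels against the top generator of $C$. The other generators of $C$ have degree less than $c$ and multidegree in $\ZZ^r_{\geq0}$. After finitely many such replacements, all generators of $Q$, and hence of $U$, have degree in $[0,t)$.

\medskip
\noindent\textbf{Step 4:} \emph{Conclusion.} Put $E_s=H^0(\cO(s\bnu-\mathbf 1))$. The line bundles attached to $U$ and $Y$ now have no higher cohomology. So $H_{\bnu}^i(U)$ and $H^i_{\bnu}(Y)$ are computed by complexes of global sections. In particular $H^0_{\bnu}(Y)=E_t/\sum_if_iE_{t-a_i}$, and $\lambda^i(Y)=0$ for $i>0$.

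Suppose $U$ has a generator $v$ of degree $0$ in cohomological degree $0$. By minimality, $E_tv$ consists of cycles, and the coefficient of $v$ in any boundary lies in $\sum_if_iE_{t-a_i}$. So $H^0_{\bnu}(U)$ surjects onto $H^0_{\bnu}(Y)$, and $\lambda^0(Y)=0$ by \eqref{eq:weak}.

Suppose there is no such generator. Since $U$ is generated in degrees less than $t$,
\[\Hom(U,Y)=\Hom(U,K)=\Hom(U,k)=0.\]
So $Y$ is a direct summand of $Q$, and $\lambda^i(Y)=0$ for $i<0$ by \eqref{eq:weak}.
\end{proof}

\section{Hilbert function of general forms}\label{se:forms}

We now prove Theorem A. Let $S=k[x_1,\dots,x_n]$ and $m=n-1$. Let $a\in\mathbb R^r_{>0}$ and $d_i/N\to a_i$. We order the degrees so that $d_1\leq\dots\leq d_r$ and $a_1\leq\dots\leq a_r$. Let $P=\bigoplus_iS_{d_i}$, let $L=k(P)$ be its function field, and let $f_1,\dots,f_r\in S_L$ be the generic forms. Put $H_i=H_i(f;S_L)$ and $b_i(j)=\dim_L(H_i)_j$. By semicontinuity, $b_i(j)$ is the least value of $\dim H_i(u;S)_j$ for $u\in P$, and it is attained for general $u$.

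\subsection{The leading term}

\begin{lemma}\label{le:toric}
Let $t>0$ be a real number different from all the $a_\sigma$, and put $j=\lfloor tN\rfloor$. Then either $b_0(j)=o(N^m)$, or $b_i(j)=o(N^m)$ for all $i\geq1$.
\end{lemma}

\begin{proof}
Choose a sequence of rational points $(a',t')\to(a,t)$, each having a positive multiple in $\ZZ^r\times(\mathbb Q\setminus\ZZ)$. Theorem \ref{th:Koszul} applies to these multiples. Passing to a subsequence, we may assume that the same alternative holds for all of them. Fix an index $i$ for which that alternative gives $\lambda^{-i}=0$. We show that $b_i(j)=o(N^m)$.

For $\Omega\subseteq\mathbb R^m$, let $k[\Omega]$ be the span of the Laurent monomials with exponents in $\Omega$. Let $B$ be a half open box with sides parallel to the axes. Polynomials $f_{l,B}\in k[a_l'\overline B]$ define a Koszul complex $\mathcal K(B)$, whose summands are the spaces $k[(t'-a'_\sigma)B]$ with $a_\sigma'<t'$. Given $\delta>0$, Theorem \ref{th:cohomology} provides a box and polynomials such that
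\begin{equation}\label{eq:box}
\dim H_i(\mathcal K(B))\leq\delta\operatorname{vol}(B).
\end{equation}
Replacing the variables by powers stretches the box, and turns $\mathcal K(B)$ into a direct sum of copies of itself. Multiplying by monomials translates the box. So there is a lattice, depending on $a',t',\delta$, such that \eqref{eq:box} can be achieved for every box with vertices in that lattice.

Identify $S_e$ with $k[e\Delta]$, where $\Delta$ is the standard simplex. Fix a large integer $\ell$, and cut $[0,1]^m$ into cubes of side $1/\ell$. For each cube $C\subseteq\Delta$, let $C'$ be the concentric cube shrunk by the factor $1-1/\ell$. Choose a box $B_C$ satisfying \eqref{eq:box}, with vertices at bounded distance from those of $NC'$. If $(a',t')$ is close enough to $(a,t)$ in terms of $\ell$, and $N$ is large, then
\[a_l'\overline{B_C}\subseteq d_lC^\circ\quad\text{for all }l,\qquad(t'-a'_\sigma)B_C\subseteq(j-d_\sigma)C^\circ\quad\text{whenever }a'_\sigma<t'.\]

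Now we degenerate $S$. Multiply the monomial with exponent $\gamma$ in $S_e$ by $s^{\omega(\gamma,e)}$, where $s\in k^*$ and
\[\omega(\gamma,e)=\sum_{u=1}^m\sum_{v=1}^{\ell-1}|\ell\gamma_u-ve|.\]
In the new basis, the structure constants of $S$ are nonnegative powers of $s$. At $s=0$, two basis elements multiply in the usual way if they lie in the cone over a common cube, and their product is zero otherwise.

Take $f_l=\sum_Cf_{l,B_C}$, written in the new basis. At $s=0$, the degree $j$ part of the Koszul complex of these forms contains $\bigoplus_C\mathcal K(B_C)$ as a subcomplex. For large $N$ the quotient has dimension at most $\eta N^m$, where $\eta\to0$ as $\ell\to\infty$ and $(a',t')\to(a,t)$. By semicontinuity, $\limsup b_i(j)/N^m\leq\eta+\delta$. Both $\eta$ and $\delta$ can be taken arbitrarily small.
\end{proof}

\begin{proposition}\label{pr:leading}
The following estimates hold uniformly in $j$.
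\begin{enumerate}
\item For $j\leq\tau N$, we have $b_i(j)=o(N^m)$ for $i\geq1$, and $b_0(j)=\varphi_a(j/N)N^m+o(N^m)$.
\item For $j\geq\tau N$, we have $b_0(j)=o(N^m)$.
\end{enumerate}
Moreover, $a_n\leq\tau\leq a_1+\dots+a_n$.
\end{proposition}

\begin{proof}
Multiplication by $x_1$ embeds the degree $j$ part of the Koszul complex in the degree $j+1$ part. Hence $|b_i(j+1)-b_i(j)|=O(N^{m-1})$ for $j=O(N)$. By the Arzel\`a-Ascoli theorem, it suffices to treat a subsequence along which each $b_i(\lfloor tN\rfloor)/N^m$ converges, uniformly on bounded sets, to a continuous function $\bar b_i(t)$.

Taking Euler characteristics gives $\sum_i(-1)^i\bar b_i=\varphi_a$. By Lemma \ref{le:toric} and continuity, wherever $\bar b_0>0$ we have $\bar b_i=0$ for $i\geq1$, and so $\bar b_0=\varphi_a$. By Theorem \ref{th:BS}, $\bar b_0(t)/t^m$ is non-increasing. Also $b_0(j)=0$ for $j\geq d_1+\dots+d_n$. So $\bar b_0$ is positive exactly on an interval $(0,\tau')$, with $\tau'\leq a_1+\dots+a_n$. By continuity, $\tau'$ is the first positive zero of $\varphi_a$. This proves (1), (2) and the upper bound on $\tau$.

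For $0<t<a_n$, only $a_1,\dots,a_{n-1}$ contribute to $\varphi_a(t)$. So $\varphi_a(t)$ is an $m$-fold difference of $t_+^m/m!$, which is positive. Hence $\tau\geq a_n$.
\end{proof}

\subsection{Exact vanishing}

The next result says that a small graded piece of the generic Koszul homology has a large annihilator. Let $H$ be one of the modules $H_i$.

\begin{proposition}\label{pr:ann}
Let $e\geq1$ and $c=3^{m-1}e$, and assume $2c<d_1$. If $\dim_LH_{j+c}<\dim S_e$, then $H_j$ is annihilated by a regular sequence of $m$ forms of degree $2c$ in $S_L$. Here the subscripts on $H$ denote graded pieces.
\end{proposition}

For integers $j$ and $b$, let $\mathfrak a(j,b)$ be the set of $\Theta\in S_b\otimes k[P]$ which annihilate the degree $j$ piece of $H$. Let $Z(j,b)\subseteq\PP^m\times P$ be its zero set. The group $\mathrm{GL}_n$ acts on $S\otimes k[P]$ and fixes the generic forms. So it preserves $Z(j,b)$, and hence each irreducible component of $Z(j,b)$.

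\begin{lemma}\label{le:zero}
Suppose $\mathfrak a(j,b)\neq0$ and $2b<d_1$. Then $Z(j-b,3b)\subseteq Z(j,b)$. Moreover, $Z(j-b,3b)$ contains no component of $Z(j,b)$ which dominates $P$ with positive dimensional fibers.
\end{lemma}

\begin{proof}
Let $\mathcal R_l$ be the kernel of the multiplication map $S_1\otimes S_{d_l}\to S_{d_l+1}$. Evaluating the linear factor of $\zeta_l\in\mathcal R_l$ at a point $x\neq0$ gives a form $\zeta_l(x)\in S_{d_l}$. The forms obtained in this way are exactly those vanishing at $x$. For $\Theta\in\mathfrak a(j,b)$, expand
\[\Theta(x,u+\zeta(x))=\sum_\gamma\Theta_\gamma(x,u)\zeta^\gamma,\]
where $u\in P$ and $\zeta$ denotes linear coordinates on $\bigoplus_l\mathcal R_l$.

The substitution $u\mapsto u+\zeta(x)$ defines an automorphism of $S_L[\zeta]/(\zeta)^{b+1}$. It is graded if we put $\deg\zeta=-1$, and it fixes the $x_i$ and the $f_l$. So it acts on $H[\zeta]/(\zeta)^{b+1}$. The degree $j-b$ piece of this module involves only the degrees $j-b,\dots,j$ of $H$. It is therefore annihilated by $S_b\Theta$, and so also by the image of $S_b\Theta$ under the automorphism. Hence
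\[S_{2b-|\gamma|}\,\Theta_\gamma\subseteq\mathfrak a(j-b,3b)\qquad\text{for }|\gamma|\leq b.\]
Taking $\gamma=0$ gives the first assertion. Now let $Z$ be a component as in the statement, and fix $\Theta\neq0$. It remains to find $\gamma$ with $|\gamma|\leq b$ such that $\Theta_\gamma$ does not vanish on $Z$.

We first show that $\Theta(x,u+\eta)$, as a polynomial in $\eta\in P$, has a nonzero term of degree at most $b$ for some $(x,u)\in Z$. Suppose not, and fix $(x,u)\in Z$. The map
\[\mathrm{GL}_n\times P\to(k^n\setminus0)\times P,\qquad(g,\eta)\mapsto g\cdot(x,u+\eta)\]
is smooth. Since $Z$ is invariant, the pullback of $\Theta$ lies in $(\eta)^{b+1}$. So $\Theta$ vanishes to order greater than $b$ at $(x,u)$. As $\Theta(-,u)$ has degree $b$, it is zero. Since $Z$ dominates $P$, we get $\Theta=0$, a contradiction.

So there are $u\in P$, a positive dimensional irreducible component $V\subseteq\PP^m$ of the fiber of $Z$ over $u$, and a component $\Lambda(x;\eta_1,\dots,\eta_r)$ of $\Theta(x,u+\eta)$ with the following properties. It is homogeneous in each $\eta_l\in S_{d_l}$, it has total degree at most $b$ in $\eta$, and it is not identically zero for $x\in V$.

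Replace $\eta_l$ by $\zeta_l(x)$, one index at a time. We must show that $\Lambda$ never becomes identically zero on $V$. Suppose this first happens at the index $l$. For general $\zeta_1,\dots,\zeta_{l-1},\eta_l,\dots,\eta_r$, the form
\[x\longmapsto\Lambda(x;\zeta_1(x),\dots,\zeta_{l-1}(x),\eta_l,\dots,\eta_r)\]
has degree at most $2b$, is nonzero on $V$, and vanishes on $V\cap\{\eta_l=0\}$. By Bertini's theorem, this intersection is generically reduced, of degree $d_l\deg V$. Since $2b<d_l$, this contradicts B\'ezout's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:ann}]
Put $j_0=j+c-e$. Choose $v\in H_{j_0}$ so that multiplication by $v$, from $(S_L)_e$ to $H_{j_0+e}$, has the largest possible rank. By hypothesis its kernel contains some $\Theta\neq0$. Let $v'\in H_{j_0}$. The rank does not increase along the line $v+sv'$, which forces $\Theta v'\in(S_L)_ev$. Hence $\Theta^2v'=0$. After clearing denominators, we get $\mathfrak a(j_0,2e)\neq0$.

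So the generic fiber of $Z(j_0,2e)$ over $P$ has dimension at most $m-1$. Each application of Lemma \ref{le:zero} lowers this dimension, as long as it is positive. After $m-1$ applications, the generic fiber of $Z(j,2c)$ is finite. So the $L$-span of $\mathfrak a(j,2c)$ generates an ideal of height at least $m$, and contains the required regular sequence.
\end{proof}

\begin{theorem}\label{th:Froberg}
Let $\epsilon>0$. For all large $N$:
\begin{enumerate}
\item $b_i(j)=0$ for $i\geq1$ and $j\leq(\tau-\epsilon)N$;
\item $b_0(j)=0$ for $j\geq(\tau+\epsilon)N$;
\item in both ranges, $b_0(j)$ has the value predicted by Conjecture \ref{co:Froberg}.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\epsilon<\tau$. Let $e=\lfloor\eta N\rfloor$ and $c=3^{m-1}e$, with $\eta>0$ so small that $2c<d_1$ and $2mcr\leq\epsilon N/4$ for large $N$. Note that $\dim S_e$ grows like a positive multiple of $N^m$.

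(1) We show by descending induction on $i\geq1$ that $(H_i)_j=0$ for
\[j\leq(\tau-\epsilon/2)N-2mc(r-i).\]
This is clear for $i>r$. Suppose $i\leq r$ and $(H_i)_j\neq0$ for such a $j$. By Propositions \ref{pr:leading} and \ref{pr:ann}, this space is annihilated by a regular sequence $g=g_1,\dots,g_m$ of forms of degree $2c$. So the Koszul homology $H_m(g;H_i)$ is nonzero in degree $j+2mc$. Consider the spectral sequence
\[E^2_{uv}=H_u(g;H_v)\Longrightarrow H_{u+v}(f;S_L/(g))\]
in that degree. The term $E^2_{mi}$ receives no differential. The differentials leaving it have zero target, by the induction hypothesis. So $H_{m+i}(f;S_L/(g))$ is nonzero in degree $j+2mc$. Since $m+i\geq n$, this forces $j+2mc\geq d_1+\dots+d_n$. But $j+2mc\leq(\tau-\epsilon/4)N$ and $\tau\leq a_1+\dots+a_n$. This is a contradiction for large $N$.

(2) Let $A=S_L/(f)$ and $j_0=\lceil\tau N\rceil$. By Propositions \ref{pr:leading} and \ref{pr:ann}, a regular sequence $g$ as above annihilates $A_{j_0}$. So $A_j=(A/gA)_j$ for $j\geq j_0+2c$. The forms of degree $d_n$ in $(f)$ have no common zero, so one of them completes $g$ to a system of parameters. Hence $(A/gA)_j=0$ for $j\geq d_n+2mc$. Since $a_n\leq\tau$, assertion (2) follows.

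(3) Let $c_j$ be as in Conjecture \ref{co:Froberg}. For $0\leq j\leq(\tau-\epsilon)N$, part (1) gives $c_j=\dim A_j$. These numbers are positive, since $A$ is nonzero in degree $\lfloor(\tau-\epsilon)N\rfloor$ by Proposition \ref{pr:leading}. It remains to show that $c_j\leq0$ for some $j\leq\lceil(\tau+\epsilon)N\rceil$.

For $n\leq s\leq r$, let $\tau_s=\tau(a_1,\dots,a_s)$. This is non-increasing in $s$, by Proposition \ref{pr:leading}. Multiplying a series by $1-z^d$ cannot delay its first nonpositive coefficient. So we may replace $r$ by the least $s$ with $\tau_s=\tau$. If $r=n$, the forms are a regular sequence and there is nothing to prove. If $r>n$, we may shrink $\epsilon$ so that $\tau+2\epsilon<\tau_{r-1}$. Put $A'=S_L/(f_1,\dots,f_{r-1})$ and $j=\lceil(\tau+\epsilon)N\rceil$. Then (1) for $A'$ and (2) for $A$ give
\[c_j=\dim A'_j-\dim A'_{j-d_r}\leq\dim A_j=0.\qedhere\]
\end{proof}

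\section{Applications}

In this section the characteristic is $p>0$, and $a_1,\dots,a_r$ are positive integers.

\subsection{A lower bound for $h$-functions}

\begin{theorem}\label{th:lower}
Let $(R,\mathfrak m)$ be a local ring of dimension $n$, where $2\leq n\leq r$. Let $I$ be $\mathfrak m$-primary, and let $J=(g_1,\dots,g_r)$ with $g_i\in I^{a_i}$. Then $h_{I,J}(s)\geq e(I)\Phi_a(s)$ for all $s\geq0$. If $J$ is $\mathfrak m$-primary, then $e_{HK}(J)\geq e(I)\Phi_a(\tau)$.
\end{theorem}

\begin{proof}
After a flat local extension which preserves lengths, we may assume that $R$ is complete with coefficient field $k$. Since $h_{I,J}$ is non-decreasing, we may assume $0<s\leq\tau$. Take $N=q$, $d_i=a_iq$ and $j=\lceil sq\rceil$.

For $u=(u_1,\dots,u_r)$ with $u_i\in I^{d_i}$, let $C(u)$ be the Koszul complex with terms
\[C_i(u)=\bigoplus_{|\sigma|=i}R/I^{j-d_\sigma},\]
where a nonpositive power of $I$ is the unit ideal. It depends only on the $u_i$ modulo $I^j$. So these complexes form a family over a finite dimensional $k$-vector space. Their common Euler characteristic is
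\[\sum_\sigma(-1)^{|\sigma|}l(R/I^{j-d_\sigma})=e(I)\Phi_a(s)q^n+o(q^n).\]

A minimal reduction of $I$ makes $G=\operatorname{gr}_I(R)$ a finitely generated graded module over $S=k[x_1,\dots,x_n]$. It contains a graded free submodule whose quotient has dimension less than $n$. So for general forms $f_i\in S_{d_i}$, Proposition \ref{pr:leading} gives
\[\sum_{j'<j}\dim H_i(f;G)_{j'}=o(q^n)\qquad\text{for }i\geq1.\]
Let $u_i\in I^{d_i}$ lift $f_i$. The associated graded complex of $C(u)$ is the part of the Koszul complex of $f$ on $G$ in degrees less than $j$. Hence $\dim H_i(C(u))=o(q^n)$ for $i\geq1$.

By semicontinuity, the same estimate holds for general $u$. So for general $u$ we have $\dim H_0(C(u))=e(I)\Phi_a(s)q^n+o(q^n)$. By semicontinuity again, this is a lower bound for
\[\dim H_0(C(g_1^q,\dots,g_r^q))=l\big(R/(I^j+J^{[q]})\big).\]
Divide by $q^n$ and let $q\to\infty$.
\end{proof}

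\begin{remark}
Let $R$ be standard graded, and let $J$ be an $\mathfrak m$-primary ideal generated by forms of degrees $a_i$. The same argument, applied to the single degree $\lfloor sq\rfloor$ of the Koszul complex, gives a pointwise bound: the Hilbert-Kunz density function of Trivedi \cite{Tr} is at least $e(R)\varphi_a(s)$ for $0\leq s\leq\tau$.
\end{remark}

\subsection{Sharpness, and comparison of the two multiplicities}

\begin{theorem}\label{th:sharp}
\begin{enumerate}
\item In $\widehat S=k[[x_1,\dots,x_n]]$, let $I=\mathfrak m^N$, and let $J$ be generated by general forms of degrees $a_1N,\dots,a_rN$. As $N\to\infty$, the function $h_{I,J}/e(I)$ converges to $\Phi_a$, uniformly on $[0,\infty)$.
\item The infimum of $e_{HK}(R)/e(R)$, over local rings of characteristic $p$, dimension $n$ and embedding dimension $r$, equals $\kappa(n,r)$. It is approached by completions of standard graded domains.
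\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $A=\widehat S/J$, with Hilbert series $H_A(z)$. By flatness of Frobenius, $\widehat S/J^{[q]}$ has Hilbert series $H_A(z^q)(1+z+\dots+z^{q-1})^n$. Hence
\[\sum_{j\leq sN-n}\dim A_j\leq h_{I,J}(s)\leq\sum_{j\leq sN}\dim A_j.\]
We have $e(I)=N^n$, and $A_j=0$ for $j\geq N\sum a_i$. So the assertion follows from Proposition \ref{pr:leading}.

(2) Theorem \ref{th:lower}, with $I=J=\mathfrak m$, gives $e_{HK}(R)\geq\kappa(n,r)e(R)$. Conversely, let $f_1,\dots,f_r$ be general forms of degree $N\gg0$, and let $R=k[[f_1,\dots,f_r]]\subseteq\widehat S$. This domain has dimension $n$ and embedding dimension $r$. The ring $\widehat S$ is a finite $R$-module, of rank $\rho$ say. Then
\[\rho\,e_{HK}(R)=e_{HK}((f)\widehat S)=l(\widehat S/(f)),\qquad\rho\,e(R)=e((f)\widehat S)=N^n.\]
By (1), the ratio of these two numbers tends to $\kappa(n,r)$.
\end{proof}

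\section{Questions}

Our proof gives no rate for the width of the window in Theorem A. Fr\"oberg's conjecture predicts that no window is needed.

\begin{question}\label{qe:window}
For fixed $n$, $r$ and $a$, is the number of degrees in which Fr\"oberg's formula can fail bounded independently of $N$?
\end{question}

The rings in the proof of Theorem \ref{th:sharp} are only shown to approach the bound $\kappa(n,r)$.

\begin{question}
For which $n$, $r$ and $p$ is there a local ring of dimension $n$ and embedding dimension $r$ with $e_{HK}(R)=\kappa(n,r)e(R)$?
\end{question}

\begin{thebibliography}{BMT}

\bibitem[AP]{AP} D. Abramovich and A. Polishchuk, \emph{Sheaves of $t$-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006), 89--130.

\bibitem[An]{An} D. Anick, \emph{Thin algebras of embedding dimension three}, J. Algebra 100 (1986), 235--259.

\bibitem[BMT]{BMT} A. Bayer, E. Macr\`\i\ and Y. Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov-Gieseker type inequalities}, J. Algebraic Geom. 23 (2014), 117--163.

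\bibitem[BDL]{BDL} M. Boij, E. Dannetun and S. Lundqvist, \emph{Independence of generic forms and the Fr\"oberg conjecture}, arXiv:2605.03872.

\bibitem[BS]{BS} M. Boij and G. G. Smith, \emph{Cones of Hilbert functions}, Int. Math. Res. Not. (2015), 10314--10338.

\bibitem[BFW]{BFW} H. Brenner and H. Fischbacher-Weitz, \emph{Generic bounds for Frobenius closure and tight closure}, arXiv:0810.4518.

\bibitem[BC]{BC} R.-O. Buchweitz and Q. Chen, \emph{Hilbert-Kunz functions of cubic curves and surfaces}, J. Algebra 197 (1997), 246--267.

\bibitem[Fa]{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

\bibitem[Fr]{Fr} R. Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras}, Math. Scand. 56 (1985), 117--144.

\bibitem[GM]{GM} H. Grauert and G. M\"ulich, \emph{Vektorb\"undel vom Rang 2 \"uber dem $n$-dimensionalen komplex-projektiven Raum}, Manuscripta Math. 16 (1975), 75--100.

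\bibitem[Ha]{Ha} D. Hanes, \emph{Notes on the Hilbert-Kunz function}, J. Algebra 265 (2003), 619--630.

\bibitem[HRS]{HRS} D. Happel, I. Reiten and S. Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996), no. 575.

\bibitem[HL]{HL} M. Hochster and D. Laksov, \emph{The linear syzygies of generic forms}, Comm. Algebra 15 (1987), 227--239.

\bibitem[Li]{Li} C. Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[Liu]{Liu} Y. Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021), 135--157.

\bibitem[MM]{MM} C. Meng and A. Mukhopadhyay, \emph{$h$-function, Hilbert-Kunz density function and Frobenius-Poincar\'e function}, arXiv preprint, 2023.

\bibitem[Ne]{Ne} G. Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris 355 (2017), 272--276.

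\bibitem[St]{St} R. Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods 1 (1980), 168--184.

\bibitem[Tr]{Tr} V. Trivedi, \emph{Hilbert-Kunz density function and Hilbert-Kunz multiplicity}, Trans. Amer. Math. Soc. 370 (2018), 8403--8428.

\bibitem[Wa]{Wa} Q. Wang, \emph{Fr\"oberg's conjecture for products of linear forms: split powers and inherited syzygies}, arXiv:2608.24797.

\bibitem[WY]{WY} K.-i. Watanabe and K.-i. Yoshida, \emph{Hilbert-Kunz multiplicity and an inequality between multiplicity and colength}, J. Algebra 230 (2000), 295--317.

\end{thebibliography}

\end{document}
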